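\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thmIntro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Y}{\mathcal Y}
\newcommand{\U}{\mathcal U}
\newcommand{\Past}{\operatorname{Past}}
\newcommand{\Fut}{\operatorname{Fut}}

\title{Random groups with few relators are left-orderable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a random group with $n\geq 2$ generators and any fixed number of long relators is left-orderable with overwhelming probability. By a theorem of Orlef, this is false at every positive density.
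\end{abstract}

\section{Introduction}

Left-orderability is axiomatized by infinitely many universal sentences, all true in free groups. Kharlampovich and Sklinos \cite{KS1,KS2} showed that each universal, and even each $\forall\exists$, sentence true in a nonabelian free group holds with overwhelming probability at density $d<1/16$. This does not decide whether all the axioms hold at once. At positive density they do not: Orlef \cite{Orl} proved that such a random group has no nontrivial left-orderable quotient. His argument needs exponentially many relators and leaves open the few-relator model, that is, density $0$. We settle that case.

\begin{thmIntro}
Let $n\geq 2$ and $k\geq 1$. With overwhelming probability, a random group with $n$ generators and $k$ relators is left-orderable.
\end{thmIntro}

For $k=1$ this follows from the local indicability of torsion-free one-relator groups \cite{Bro,How}. For $k\geq n$ a random group has finite abelianization, so it is not locally indicable. To our knowledge it was not known to act nontrivially on the line at all.

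Our argument loosely resembles that of \cite{KS2}. There, a sentence is validated by formal solutions on finitely many strata, the tuples on which a formal solution fails are passed to the next step, and the argument is completed by lifting to the free group. Here the unknowns are homeomorphisms of $\R$. We cut $\R$ into finitely many strata modulo a translation, and on each stratum we solve a relator formally for one of its letters. The points where this solution involves another unknown are passed to the next step, and they shrink to a nowhere dense set. A generic point stabilizer then lifts to the free group, and this supplies the order.

The use of ordered lifts of a relator with an exposed edge comes from the stackings of Louder and Wilton \cite{LW}; see also \cite{HW}. For the relation between ping-pong actions and orders on free groups see \cite{MR}. The main work is to produce the strata, which we do by steering the orbits of a ping-pong action.

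\section{Preliminaries}

\subsection{The few-relator model}

Let $\F=\langle e_1,\dots,e_n\rangle$ be free. Put $q=2n-1$, $x=e_1$, $y=e_2$ and $\Y=\{e_2^{\pm1},\dots,e_n^{\pm1}\}$.

\begin{definition}
A \emph{random group with $k$ relators at length $\ell$} is $\Gamma=\langle e_1,\dots,e_n\mid r_1,\dots,r_k\rangle$, where the $r_i$ are independent uniform reduced words of length $\ell$. A property holds \emph{with overwhelming probability} (w.o.p.) if its probability tends to $1$ as $\ell\to\infty$.
\end{definition}

The cyclic reduction of $r_i$ has length at least $\ell/2$ w.o.p., and it is uniform given its length. So we assume that the $r_i$ are uniform cyclically reduced words of prescribed lengths in $[\ell/2,\ell]$. Our estimates are uniform in these lengths, and therefore also cover relators of length at most $\ell$. We view the relators as $k$ labelled cycles, whose vertices we call \emph{positions}.

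Throughout, $\ell$ is large, and
\begin{gather*}
\nu=\lfloor 0.01\log_q\ell\rfloor,\qquad p=2\nu+1,\qquad \lambda=\lfloor 0.44\log_q\ell\rfloor,\\
\eta=\lceil 10\log_q\ell\rceil,\qquad D=100\eta,\qquad R=\lceil(\log\ell)^2\rceil,\\
T_0=\lfloor\ell^{0.36}\rfloor,\qquad T=\lfloor\ell^{0.47}\rfloor,\qquad L=10\lfloor\ell^{0.52}/10\rfloor .
\end{gather*}

A word is \emph{normal} if it is reduced and contains neither $x^{\nu+1}$ nor $x^{-\nu-1}$. A random reduced word of length $O(R)$ is normal with probability $1-o(1)$. A \emph{key} is a normal word of length $\lambda$ that begins and ends with $y$. There are $\Theta(q^\lambda)$ keys. A \emph{core} is a word
\[
u\,x^p\,u^{-1}\,w\,x^p\,u'^{-1},
\]
where $u,u'$ are keys and $w$ is a normal word of length $D$ that begins with $x$ and ends with $u'$.

\begin{lemma}
The following hold w.o.p.
\begin{itemize}
\item[(P)] A word of length $\eta$ can be read along the cycles from at most one starting position and direction.
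\item[(W)] Every subword of length $R$ of a relator is a concatenation of at most $500$ normal words.
\end{itemize}
\end{lemma}

\begin{proof}
A failure of (P) has probability $O(\ell^2q^{-\eta})$. A failure of (W) gives $200$ disjoint occurrences of $x^{\pm(\nu+1)}$ in a subword of length $R$. This has probability $O(\ell(2Rq^{-\nu})^{200})=o(1)$.
\end{proof}

\begin{lemma}\label{plant}
Up to an error $o(1)$ in total variation, the relators can be sampled as follows. In each $r_i$ choose at random a position in $[0.3|r_i|,0.4|r_i|]$ and a position in $[0.6|r_i|,0.7|r_i|]$. Place independent uniform cores there. Fill the three remaining \emph{pieces} with independent uniform reduced words. Finally, condition on the result being cyclically reduced, an event whose probability is bounded below.
\end{lemma}

\begin{proof}
In a uniform reduced word, let $Z_1,Z_2$ count the cores beginning in the two ranges. A core begins at a given position with probability $\Theta(q^{-2\lambda-2p})$, so $\mathbb EZ_j\geq\ell^{0.07}$. The letters form an exponentially mixing Markov chain and cores have length $O(\log\ell)$. Hence $\operatorname{Var}Z_j=o((\mathbb EZ_j)^2)$, and $Z_1Z_2/\mathbb E(Z_1Z_2)\to1$ in $L^1$.

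This quotient is the density of the law obtained by choosing two positions at random and conditioning on cores there. Given the positions, that law is the one described, conditioned on being reduced. Further conditioning on cyclic reducedness, which has probability bounded below, keeps the error $o(1)$.
\end{proof}

We work in this model without the final conditioning, and disregard the outcomes that are not cyclically reduced. We fix the positions of the $2k$ cores and their middle words $w$. We may assume that their keys $u'$ are distinct. These are the \emph{splitting keys}, and all other keys are \emph{ordinary}. The first keys $u$ of the cores, and the pieces, remain random.

\subsection{Validation of the relators on the line}

Let $\F$ act on $\R$, on the right, by increasing homeomorphisms commuting with $z\mapsto z+L$. Suppose that each $r_i$ fixes every point of a given nonempty, discrete, $L$-periodic set. Transporting these sets around the cycles gives a set $P_t\subset\R$ for each position $t$. A closed interval between consecutive points, transported around its cycle, is a \emph{cell}. We write $I(e,t)$ for the interval of the cell $e$ at the position $t$. The cells are our strata.

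Suppose that each cell is given, $L$-periodically, a proper subpath of its cycle, called its \emph{stretch}, and three disjoint edges of the stretch. Each of these edges, together with the intervals of the cell at its two ends, is a \emph{door}. We assume:

\begin{itemize}
\item[(D1)] If $t$ lies in the stretch of $e$, then $I(e,t)$ contains no point of $P_{t'}$ for any $t'\neq t$. Adjacent cells of a relator have disjoint stretches.
\end{itemize}

In particular the intervals of distinct doors are disjoint.

A \emph{foreign crossing} of $e$ consists of an edge $(t,t+1)$ of its cycle and a door at a different edge, such that the door, suitably oriented, carries the same letter and has an entry interval that meets $I(e,t)$. Since the relators are cyclically reduced, the entry position of the door is not $t$ and its exit position is not $t+1$. By (D1), the entry interval lies in the interior of $I(e,t)$, and the edge $(t,t+1)$ is outside the stretch of $e$. Transport the entry interval backwards along the cycle to the end of the stretch of $e$, and call the result the \emph{shadow} of the crossing. Our second assumption is:

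\begin{itemize}
\item[(D2)] Distinct foreign crossings of a cell have disjoint shadows.
\end{itemize}

\begin{proposition}\label{criterion}
Under (D1) and (D2), the group $\Gamma$ acts on $\R$ by increasing homeomorphisms so that some point has a free stabilizer. In particular $\Gamma$ is left-orderable.
\end{proposition}

\begin{proof}
We may replace the map across each door by any increasing homeomorphism between its two intervals, and we always do so $L$-periodically. By (D2), this changes the transport of a cell outside its stretch only on the shadows. On a shadow, the only map that matters is the one across the corresponding door.

Call the middle door of $e$ its \emph{main door}. Let $\psi_e\colon J_e\to J'_e$ be the map across it, and let $w_e$ be the rest of the relator, which leads from $J'_e$ to $J_e$. On the cell $e$ the relator has the formal solution
\begin{equation}\label{formal}
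\psi_e=(w_e|_{J'_e})^{-1}.
\end{equation}

The right-hand side involves the unknowns only through the finitely many foreign crossings $\kappa$ of $e$ with main doors. Let $\alpha_\kappa$ transport the entry interval of $\kappa$ backwards into $J'_e$, and let $\beta_\kappa$ transport its exit interval forwards into $J_e$. By (D2), the only door used by $\alpha_\kappa$ is the third door of $e$, and the only door used by $\beta_\kappa$ is the first. The shadows are disjoint and interior, so we can choose the maps across these two doors to make every $\alpha_\kappa$ and $\beta_\kappa$ affine with slope at most $1/2$.

On the image of $\beta_\kappa$, the right-hand side of \eqref{formal} is now $\alpha_\kappa\circ\psi_{e'}^{\pm1}\circ\beta_\kappa^{-1}$, where $e'$ is the cell that owns the crossed door. Off these images it does not depend on the unknowns. It therefore defines a contraction of the space of families $(\psi_e)$, with the complete metric
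\[
\max_e\max\bigl(\|\psi_e-\tilde\psi_e\|_\infty,\ \|\psi_e^{-1}-\tilde\psi_e^{-1}\|_\infty\bigr).
\]
At its fixed point \eqref{formal} holds on every cell. The cells of a relator cover $\R$, so every relator acts trivially and $\Gamma$ acts on $\R$.

A point in the interior of $J_e$ determines an edge across the main door and a relator loop through that edge. The loop has at most one foreign crossing with a main door. Give the edge \emph{depth} $0$ if there is none. Otherwise give it depth one more than the depth of the crossed edge.

The endpoints of edges of infinite depth lie in nested images of the maps $\alpha_\kappa,\beta_\kappa$. These images shrink geometrically, and points near the ends of any door have depth $0$. So these endpoints form a closed nowhere dense set. By Baire's theorem, some orbit $z\cdot\Gamma$ avoids this set and all the $P_t$.

Let $S$ be the stabilizer of $z$. Consider the corresponding cover of the presentation complex, with vertex set $z\cdot\Gamma$. Its $2$-cells are in bijection with its edges across main doors. Each $2$-cell contains its own edge once and at most one other such edge, of smaller depth. So the cover is obtained from a graph by elementary expansions, taken in order of depth. Hence $S$ is free, and it lifts isomorphically to a subgroup of $\F$.

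Choose a left order on $S$. The elements $g$ with $z\cdot g>z$, together with the positive elements of $S$, form the positive cone of a left order on $\Gamma$.
\end{proof}

\subsection{An action of the free group with switches}

We begin with a model action, written $z*g$, that commutes with $z\mapsto z+1$. Put $z*x=z+1/p$. Choose disjoint closed intervals $D_g\subset(0,1/p)$ for $g\in\Y$. Let $g\in\Y$ map the closure of each component of $\R\setminus(D_{g^{-1}}+\Z)$ onto an integer translate of $D_g$, with $D_g*g\subset D_g$.

Put $\Phi=(0,1/p)\setminus\bigcup_gD_g$. Normal words are normal forms for $(\Z/p)*\F_{n-1}$. By ping-pong, the sets $\Phi*\gamma+\Z$ with $\gamma$ normal are pairwise disjoint. We say that their points have \emph{address} $\gamma$.

Let $u$ be a normal word with first letter $g\in\Y$ and last letter in $\Y$. Let $C(u)\subset(0,1/p)$ be the image under $u$, modulo $\Z$, of the complement of the interior of $D_{g^{-1}}$. This is a closed interval whose two ends lie in the closures of components of $\Phi*u$. A point that has an address lies in $C(u)+\Z$ exactly when its address ends with $u$.

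We now alter $x$ on the \emph{gate} $[\nu/p,(\nu+1)/p]+\Z$. Choose points
\[
0=\sigma_0<\dots<\sigma_m=1/p,\qquad 0=\sigma'_0<\dots<\sigma'_m=1/p
\]
as follows.
\begin{itemize}
\item For each key $u$, each sequence has one point in the leftmost and one in the rightmost component of $\Phi*u$ in $C(u)$.
\item For a splitting key $u'$, with middle word $w$, each sequence has one more point between these two. The extra $\sigma_i$ has address $y^{-1}w$, and the extra $\sigma'_i$ has address $u'$.
\item There are no other inner points.
\end{itemize}
For $s\in\Z$, the intervals
\[
[\sigma_i,\sigma_{i+1}]+\nu/p+s\qquad\text{and}\qquad[\sigma'_i,\sigma'_{i+1}]+(\nu+1)/p+s
\]
are the two sides of a \emph{slot}.

Take short open intervals at both ends of the first side, called \emph{backward zones}, and at both ends of the second side, called \emph{forward zones}. Omit the backward zone at $\sigma_m$ and the forward zone at $\sigma'_0$. Take also a \emph{start zone} in $\Phi$. All zones are chosen $1$-periodically. With the $\sigma_i,\sigma'_i$ in general position and the zones short, each zone has a single address, and zones that differ modulo $\Z$ pull back to disjoint subsets of $\Phi$.

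The zones at the extra $\sigma_i$ have address $y^{-1}wx^\nu$, of length less than $2D$. All other zones have addresses of length less than $\eta$.

The generator $x$ will map the first side of each slot onto the second. The slot \emph{pushes right} if $x$ maps the complement of the left backward zone onto the closure of the right forward zone. Then $x^{-1}$ maps the complement of the right forward zone onto the closure of the left backward zone. \emph{Pushing left} is the mirror image.

In the \emph{default action}, every slot pushes right, except that the left one of the two slots of a splitting key pushes left. This action commutes with $z\mapsto z+1$.

The slot of an ordinary key $u$ with a given $s\in\Z/L$ is the \emph{switch} $(s,u)$. To \emph{flip} it is to make it push left. Any set of flipped switches, called a \emph{setting}, defines an action $z\cdot g$ that commutes with $z\mapsto z+L$. In this action every letter moves points by less than $1$.

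A step \emph{crosses the gate} if it applies $x^{\pm1}$ to a point whose address ends with $x^{\pm\nu}$, with the same sign. Any other step by a letter $g$ replaces the address $\gamma$ by the free reduction of $\gamma g$.

A \emph{state} is an interval $G\cdot v$, where $G$ is a zone and $v$ is a reduced word read from $G$ without crossing the gate. We call $v$ the \emph{trail} of the state. The \emph{last letter} of the state is the last letter of $v$. If $v$ is empty, the last letter is $x$ for a forward zone and $x^{-1}$ for a backward zone, and the start zone has none. A \emph{walk} starts in a state and reads a reduced word that does not begin with the inverse of the last letter.

\begin{lemma}\label{walks}
In any setting the following hold.
\begin{enumerate}
\item[(a)] Each step of a walk maps its state into a state whose last letter is the letter just read. A crossing maps the state into a zone.
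\item[(b)] While reading a normal word, a walk crosses the gate at most once. If this word has length $10D$, the resulting address ends with its last $5D$ letters.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A state that meets a zone is that zone, because a nonempty trail changes the address. So a state about to cross with the letter $x$ misses all backward zones. It lies in one slot and is sent into a forward zone. The letter $x^{-1}$ is symmetric.

(b) Once a letter of $\Y$ lengthens the address, so do all later letters of the normal word, and there is no further crossing. After a crossing, at most $\nu-1$ letters of the current power of $x$ remain, so the next letter of $\Y$ lengthens the address. Without a crossing, only the first $2D$ letters of a trail can shorten the address.
\end{proof}

A time $t$ in a word is a \emph{rest time} if the last $10D$ letters form a normal word ending in $\Y$. Let $C_t=C(v)$, where $v$ is the longest suffix of the last $5D$ letters that begins in $\Y$. At time $t$, every walk lies in $C_t+s$ for some integer $s$, its \emph{sheet}.

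Since $v$ is longer than the address of any zone, the next crossing maps all of $C_t+s$ into a single zone. Thus the later sheets of a walk depend only on $s$, the word and the setting. In the default action their increments do not depend on $s$.

\begin{lemma}\label{patterns}
Suppose that a walk is at a rest time and has just read an ordinary key $u$.
\begin{enumerate}
\item[(a)] Suppose that it next reads $x^{\pm p}u^{-1}v$, where $u^{-1}v$ is normal and ends at a rest time. Then it crosses exactly one switch, and flipping this switch changes its final sheet by $\mp1$.
\item[(b)] Suppose that $u$ begins a core, and that the core is followed by a normal word up to a rest time. Take walks in the sheets $s$ and $s+1$, of which the first crosses an unflipped switch and the second a flipped one. Then the first ends in the sheet given by the default action, and the second ends one sheet higher. While $w$ is being read, every address that occurs between the two walks ends with the part of $w$ read so far.
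\end{enumerate}
\end{lemma}

\begin{proof}
After $x^{\pm p}$ the walk has address $u$, and it lies at the left or right end of a translate of $C(u)$ according to the switch. After $u^{-1}$ it has empty address, and lies at the corresponding end of a component of $\R\setminus(D_{y^{-1}}+\Z)$.

The right outcome and the left outcome increased by $1$ lie in the components of $\Phi+\Z$ on the two sides of one translate of $D_{y^{-1}}$. The next letter is not $y$. So the interval between them is carried along a normal word without cancellation, and ends in a single sheet. This proves (a).

It also proves the last claim of (b), where the two walks bound just such an interval. After $w$, this interval contains a translate of the extra point $\sigma_i$ with address $y^{-1}w$. At the second crossing, the first walk is therefore pushed left and the second is pushed right. The argument for (a), applied to $u'$, puts them one sheet apart. The first walk has landed in the same zones as in the default action.
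\end{proof}

\section{Main Theorem}

We read the relators one after another and flip switches so as to steer four walks along each. We then check (D1) and (D2) for the resulting action.

\subsection{Critical times}

Rest times cut a relator into \emph{segments}. Under (W), every subword of length $R/4$ contains a rest time. To a time $t$ whose next letter is $x^{\pm1}$ we attach two sets of ordinary keys. For other times both sets are empty.

Let $t^-$ be the last rest time up to $t$. Start a walk in $C_{t^-}$, and allow it to land in either end zone whenever it crosses a switch. Let $\Past(t)$ be the set of keys of the switches that such walks cross at step $t+1$. We set $\Past(t)=\emptyset$ if the $R$ letters up to $t+1$ violate (W). This set depends only on those letters, and $|\Past(t)|\leq2^{500}$ by Lemma \ref{walks}(b).

Let $\Fut(t)$ be the set of keys $u$ with the following property. The side of the slot of $u$ on which step $t+1$ lands is stretched to length more than $1/2$ by the default action of the letters $t+2,\dots,t+R$. This set depends only on the letters from $t+1$ on. Since the default action commutes with $z\mapsto z+1$, we have $|\Fut(t)|\leq1$.

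For a uniform reduced word, let $\pi(u)$ be the probability that $u\in\Past(t)$. Let $f(u)$ be the larger of the two probabilities that $u\in\Fut(t)$ given that letter $t+1$ is $x$, or $x^{-1}$. Both $\sum\pi(u)$ and $\sum f(u)$ are bounded. So the set
\[
\U=\{u\text{ ordinary}:\ \pi(u),f(u)\leq q^{-\lambda}\log\ell\}
\]
contains all but a proportion $o(1)$ of the keys. The first keys of the cores played no part in its definition, so we may take them to be uniform in $\U$. Only switches with keys in $\U$ will be flipped.

\begin{definition}
A time $t$ is \emph{critical with key $u$} if $u\in\U\cap\Past(t)$ and the two possible landings in a switch with key $u$ at step $t+1$, continued by the default action, give different sheets at the end of the segment. A segment is \emph{critical} if it contains a critical time or the crossings of a core.
\end{definition}

Whether $t$ is critical is known at the end of its segment. Walks in different sheets stay more than $1/2$ apart under the default action, so the key of a critical time lies in $\Fut(t)$. Let $t$ be at distance at least $R$ from the ends of its piece. By the Markov property,
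\begin{equation}\label{crit}
\Pr\bigl(t\text{ is critical}\mid\text{letters up to }t+1\bigr)\leq\ell^{-0.44+o(1)},
\end{equation}
and for each $u\in\U$,
\begin{equation}\label{key}
\Pr\bigl(u\in\Past(t)\cap\Fut(t)\bigr)\leq\ell^{-0.88+o(1)}.
\end{equation}

\begin{lemma}\label{hybrid}
Let a walk begin a segment in the sheet $s$. Its sheet at the end depends only on the switches $(s',u)$ with $|s'-s|\leq R$ and $u\in\Past(t)$ for some $t$ in the segment. It is the sheet given by the default action, unless one of these switches is flipped and its key is the key of a critical time of the segment.
\end{lemma}

\begin{proof}
The walk can cross no other switches, which proves the first claim. For the second, use the given setting up to time $t$ and the default action afterwards. As $t$ runs through the segment, this interpolates between the two outcomes. If the outcome changes from $t$ to $t+1$, then step $t+1$ crosses a flipped switch, and $t$ is critical with the key of that switch.
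\end{proof}

Fix $z_0$ in the start zone. For each relator, the \emph{default walk} reads it from $z_0$ under the default action.

\begin{lemma}\label{spread}
\begin{enumerate}
\item[(a)] W.o.p. each default walk ends at distance $o(L)$ from $z_0$.
\item[(b)] Condition on all letters except a subword of length between $T_0/2$ and $T_0$ in one piece. At a later rest time determined by the known letters, the sheet of the default walk lies in a given class modulo $L$ with probability at most $\ell^{-0.18+o(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $\delta(v)=0\cdot v$ in the default action. Then $|z\cdot v-z-\delta(v)|<1$ for all $z$. So $\delta$ is additive up to an error $1$, and $\delta(v^{-1})=-\delta(v)+O(1)$. By symmetry, $\delta$ has bounded mean on a piece.

The continuations of two different letters can be coupled to agree after a bounded expected time. Hence the martingale that exposes the letters one by one has bounded increments, and the variance is $O(\ell)$. Chebyshev's inequality gives the bound $\ell^{0.51}$ on each piece w.o.p.

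(b) Cut the subword into intervals of length $30D$. Call an interval a \emph{toggle} if it reads a normal word $v\,yx^{\pm1}y\,v'$ ending in $\Y$, with $|v|=10D$. Given all other letters, an interval is a toggle with probability bounded below. So, outside an event of superpolynomially small probability, there are $\Omega(T_0/D)$ toggles.

After the first $y$ the walk is in a translate of $D_y$. The letters $x$ and $x^{-1}$ take it to adjacent components of $\R\setminus(D_{y^{-1}}+\Z)$. So the choice of sign changes all later sheets by exactly $1$. Given everything else, the signs are independent and uniform. There are fewer than $L$ of them, and the binomial bound $O(\sqrt{D/T_0})$ finishes the proof.
\end{proof}

\subsection{Steering}

For each relator take four walks, its \emph{guides}, starting at
\[
A^\pm=z_0\pm L/10,\qquad B^\pm=z_0+L/2\pm L/10.
\]
The \emph{offset} of a guide at a rest time is its sheet minus the sheet of the default walk.

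\begin{proposition}\label{steer}
W.o.p. there is a setting in which the following hold for every relator $r$.
\begin{enumerate}
\item[(i)] $A^\pm\cdot r\in(A^-,A^+)$ and $B^\pm\cdot r\in(B^-,B^+)$.
\item[(ii)] At the first core, the guides $A^\pm$ are in the situation of the first walk of Lemma \ref{patterns}(b), and the guides $B^\pm$ are in that of the second, for a common $s$.
\item[(iii)] At the second core the same holds for $B^\pm$ and $A^\pm+L$.
\end{enumerate}
\end{proposition}

\begin{proof}
Cut the relator into \emph{blocks} of length between $T$ and $2T$. There are $\Theta(\ell^{0.53})$ blocks, and we assign each segment to the block in which it ends. Let the cores begin in the blocks $m_1$ and $m_2$, and put $d(m)=\min_j|m-m_j|$.

The \emph{target} of $A^\pm$ is always $0$. The target of $B^\pm$ in block $m$ is $\theta(m)$ if $m\leq(m_1+m_2)/2$, and $L-\theta(m)$ otherwise, where
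\[
\theta(m)=\min\bigl(L/2,\ \max(1,d(m))\bigr).
\]
Targets change by at most $1$ from one block to the next.

An \emph{opportunity} is a segment as in Lemma \ref{patterns}(a) with $u\in\U$. One of either prescribed sign begins at a given time with probability $\Omega(\ell^{-0.46})$. Testing disjoint windows shows that w.o.p. every block contains at least two opportunities of each sign.

W.o.p. the first and last $3R$ letters of every piece are normal. Together with \eqref{crit}, this shows that w.o.p. no time of a piece within $T_0+2R$ of its ends is critical.

\medskip
\noindent\textbf{The procedure.} We keep a set of \emph{frozen} switches, initially empty, which will never be changed again. A critical time with key $u$ is a \emph{collision} if, at the start of its segment, some guide has a sheet $s$ for which a switch $(s',u)$ with $|s'-s|\leq R$ is frozen. We use the same term for the first crossing of a core. The segments are treated in order.

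\begin{enumerate}
\item At an opportunity without a collision, flip the switch crossed by a guide whenever this brings its offset closer to its target.
\item At the first core of a relator, flip the switch crossed by $B^\pm$. At the second, flip the switch crossed by $A^\pm$.
\item After a critical segment, freeze for each guide all the switches listed in the first sentence of Lemma \ref{hybrid}.
\end{enumerate}

We stop with failure in any of these cases:
\begin{itemize}
\item the letters read violate reducedness or (W);
\item more than $\ell^{0.561}$ switches are frozen;
\item an $A$-guide and a $B$-guide have congruent offsets modulo $L$;
\item a core meets a collision, or finds a guide off its target.
\end{itemize}

Flipped switches are frozen at once. By Lemma \ref{hybrid}, later flips do not change the sheets already computed. Guides that share a switch in step 1 have the same offset and target, so that step is consistent.

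An offset changes only through step 1, or by at most $R$ in a segment with a collision. By Lemma \ref{patterns}(b), a core leaves the offsets unchanged. Each critical segment freezes $\ell^{o(1)}$ switches. By \eqref{crit} and Markov's inequality, w.o.p. the bound $\ell^{0.561}$ is never reached.

\medskip
\noindent\textbf{Collisions are rare.} Let $t$ be at distance at least $T_0+2R$ from the ends of its piece. There are two ways in which $t$ can be a collision.

First, some earlier segment ending after $t-T_0$ may be critical. Apply \eqref{crit} to the earlier critical time and then to $t$. The probability of this case is at most $\ell^{0.36-0.88+o(1)}$.

Otherwise, the offsets and the frozen set at time $t^-$ are those known at time $t-T_0$. Condition on the letters up to $t-T_0$, and fix a frozen switch $(s',u)$. It causes a collision only if $u\in\Past(t)\cap\Fut(t)$ and the sheet of the default walk at $t^-$ lies in one of $O(R)$ known classes modulo $L$.

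The first event depends on the letters within $R$ of $t$, and \eqref{key} bounds its conditional probability up to a constant factor. Given these letters too, Lemma \ref{spread}(b) bounds the probability of the second. Summing over the frozen switches gives
\[
\ell^{\,0.561-0.88-0.18+o(1)}=\ell^{-0.499+o(1)}.
\]

Consequently the number $X_m$ of such collisions in block $m$ has expectation at most $\ell^{-0.028}$. Markov's inequality, applied at dyadic scales, shows that w.o.p.
\begin{equation}\label{max}
\sum_{|m-m_j|\leq d}X_m\leq\ell^{-0.02}(d+1)\qquad\text{for } j=1,2\text{ and all }d\geq0.
\end{equation}

Now consider a core. W.o.p. there is no critical time in the $T_0+2R$ steps before it. Its first key is uniform in $\U$ and independent of the past. Apply Lemma \ref{spread}(b) at the last rest time of the preceding piece. The probability of a collision at the core is then at most $o(1)+\ell^{0.561-0.44-0.18+o(1)}=o(1)$.

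\medskip
\noindent\textbf{The guides follow their targets.} Let $\varepsilon_m$ be the distance from the offset of a guide to its target at the end of block $m$, so that $\varepsilon_0=L/10$. In a block without collisions, two opportunities of each sign are available. Hence, until the procedure fails,
\[
\varepsilon_m\leq\max(\varepsilon_{m-1}-1,0)+R^2X_m .
\]
Iterating and using \eqref{max}, we obtain
\begin{equation}\label{error}
\varepsilon_m\leq\max(L/10-m/2,\,0)+R^2\ell^{-0.02}(d(m)+1).
\end{equation}
The last term is $o(L)$. At rest times inside block $m$, the distance to the target is at most $\varepsilon_{m-1}+1+RX_m$.

If $d(m)\leq\ell^{0.01}$, then $X_m=0$ and $\varepsilon_{m-1}=\varepsilon_m=0$. So the offsets pass directly from one target to the next, and they are on target at both cores.

If $d(m)>\ell^{0.01}$, the errors are $o(\theta(m))$, apart from the first term of \eqref{error}. That term is at most $L/10$, and it vanishes unless $\theta(m)=L/2$.

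In both cases the offset of a $B$-guide exceeds that of an $A$-guide by a number strictly between $0$ and $L$. So w.o.p. the procedure does not fail, and (ii) and (iii) hold. The final offsets are $o(L)$ for $A^\pm$ and $L/2+o(L)$ for $B^\pm$. Together with Lemma \ref{spread}(a), this gives (i).
\end{proof}

\subsection{Left-orderability}

\begin{theorem}\label{main}
Let $n\geq2$ and $k\geq1$. W.o.p. a random group with $n$ generators and $k$ relators acts on $\R$ by increasing homeomorphisms so that some point has a free stabilizer. In particular it is left-orderable.
\end{theorem}

\begin{proof}
Assume (P), and take the setting given by Proposition \ref{steer}. By (i), each relator $r$ has fixed points $a\in[A^-,A^+]$ and $b\in[B^-,B^+]$. From the first crossing of the first core onwards, the interval between the two $A$-guides lies in a state, and so does the interval between the two $B$-guides. Since $r$ is cyclically reduced, the closed orbits of $a$ and $b$ along $r$ are walks.

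Use the fixed points $\{a,b\}+L\Z$. Modulo $L$ there are two cells, $[a,b]$ and $[b,a+L]$. Assign the first core to the former and the second core to the latter. Number the positions in the middle word $w$ of the assigned core from $0$ to $100\eta$. Let the stretch run from $20\eta$ to $80\eta$, with doors beginning at $30\eta$, $50\eta$ and $70\eta$.

Let $t$ lie in the stretch of $e$. By (ii), (iii) and Lemma \ref{patterns}(b), every address that occurs in $I(e,t)$ ends with the $10\eta$ letters preceding $t$.

\medskip
\noindent\textbf{Claim.} \emph{Let $z$ lie in a state whose trail is read along a cycle, in either direction, up to a position $t'$. If $z\in I(e,t)$ with $t$ in the stretch of $e$, then $t'=t$.}

\medskip
The address of $z$ is $\gamma v$, where $\gamma$ is a prefix of the address of a zone and $v$ is a suffix of the trail. If $|v|\geq\eta$, then (P) gives $t'=t$.

Otherwise $|\gamma|\geq9\eta$, so the zone has an address of the form $y^{-1}wx^\nu$. By (P), $w$ belongs to the core of $e$, and $\gamma$ stops at the position $t-|v|$. The trail has therefore cancelled at least $20\eta$ letters. By (P) again, the trail runs backwards along this very core. It then goes on cancelling until it ends, so $v$ is empty and $t'=t$. This proves the Claim.

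\medskip
\noindent\textbf{Condition (D1).} The closed orbits cross the gate in every lap. So each point of $P_{t'}$ lies in a state whose trail is read along the cycle up to $t'$, and the Claim applies. Adjacent cells use different cores, so their stretches are disjoint.

\medskip
\noindent\textbf{Condition (D2).} Suppose that two foreign crossings of a cell have intersecting shadows. They occur at different edges, because doors are disjoint. Let $v$ be the word between these edges. Let $J_1$ be the exit interval of the first door, at the position $t_1$. Let $J_2$ be the entry interval of the second door, at the position $t_2$. The word $v$ is read from a position $t'_1\neq t_1$ to a position $t'_2\neq t_2$.

The intervals $J_1\cdot v$ and $J_2$ meet, so one contains an endpoint of the other. Reversing the direction of reading if necessary, we find an endpoint $z$ of $J_1$ with $z\cdot v\in J_2$.

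The address of $z$ is the prefix of $w$ up to $t_1$, and its trail ends with that prefix. By (P) and $t'_1\neq t_1$, the word $v$ cancels $c<\eta$ of these letters. The rest $v'$ of $v$ is read by a walk. If this walk crosses the gate, the Claim gives $t'_2=t_2$, a contradiction.

So the address of $z\cdot v$ is the prefix of $w$ up to $t_1-c$, followed by $v'$. If $|v'|\geq\eta$, then (P) again gives $t'_2=t_2$. Hence $|v'|<\eta$. Now (P) shows that $t_2$ lies in the same stretch as $t_1$, and that $v'$ is the word from $t_1-c$ to $t_2$.

As $v$ is reduced, it labels the path from $t_1$ to $t_2$, which has length less than $\eta$. The two doors are therefore at the same edge. If $t_2=t_1$, then $v$ is empty and the letters of the two crossings are inverse to each other. If $t_2\neq t_1$, then $v$ is the inverse of the letter of the first crossing. Both cases contradict the fact that the relator is cyclically reduced.

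\medskip
Proposition \ref{criterion} now applies.
\end{proof}

Left-orderable groups have unique products \cite{DNR}. We thus also obtain a positive answer, in the few-relator model, to Delzant's question whether unique products are generic (see \cite{Ste}).

\begin{corollary}
W.o.p. a random group $\Gamma$ with $n\geq2$ generators and $k$ relators has the unique product property. In particular, for every field $K$, the algebra $K[\Gamma]$ has no zero divisors and only trivial units.
\end{corollary}

The number $k$ is fixed throughout. We do not determine the growth rate of $k$ at which Theorem \ref{main} gives way to Orlef's theorem.

\end{document}
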